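\documentclass{amsart}

\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mainthm}{Theorem}
\newtheorem*{maincor}{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\rhob}{\bar{\rho}}
\newcommand{\rhot}{\tilde{\rho}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\A}{\mathfrak{a}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PR}{\mathcal{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\Nm}{\mathrm{N}}
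\newcommand{\gb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\newfont{\cyrr}{wncyr10}
\newcommand{\Sha}{\mbox{\cyrr Sh}}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Generic position of deformation spaces]{Generic position of Galois
deformation spaces of squarefree level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix an $n$-dimensional mod $p$ Galois representation of a number field, with
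large image. As the level runs over squarefree products of level raising
primes, we determine the limiting distribution of the universal deformation
ring together with the local restrictions of the universal deformation. It is
the distribution of a Haar-random complete intersection over the local
deformation rings. It follows that at almost all levels the global deformation
space meets a given local condition in the expected dimension. For smooth local
conditions we compute the proportion of unobstructed levels, and we show that
almost all of the rings are regular away from the closed point. No parity or
automorphy hypothesis is used.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a number field, let $k$ be a finite field of characteristic $p$ and
order $\kappa$, and let
\[\rhob : G_{F} \to \GL_{n} k\]
be continuous and absolutely irreducible. Write $W$ for the Witt vectors of $k$
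and $\g$ for the trace zero adjoint representation of $\rhob$. Fix a lifting
$\delta : G_{F} \to W^{\times}$ of $\det \rhob$, and a finite set $S$ of places
containing those above $p\infty$ and those at which $\rhob$ or $\delta$
ramifies. All deformations will have determinant $\delta$.

If $H^{2}(G_{F,S},\g)=0$, then the deformation problem is \emph{unobstructed}
and its universal ring is a power series ring over $W$ \cite{Mazur}. Weston
proved that the mod $\lambda$ representation of a newform of weight at least
$3$ is unobstructed for all but finitely many $\lambda$ \cite{Weston1}, and he
bounded the exceptions when the level is squarefree \cite{Weston2}; see
\cite{Guiraud} for higher rank. In general, Galois cohomology shows only that
the global ring is cut out over the local deformation rings by a known number
of equations \cite{Boeckle,Kisin1}. These equations are expected to be in
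general position. Mazur's dimension conjecture is one instance of this
expectation, and the heuristics of \cite{CM,CV} are others. In this paper we
fix $\rhob$, vary the level, and prove that the equations are distributed as if
they had been chosen at random.

We assume throughout that
\begin{equation} \label{eq:hyp}
n \geq 2, \qquad p \geq 7, \qquad p \nmid n, \qquad \mu_{p} \not\subseteq F,
\qquad \SL_{n} k \subseteq \rhob(G_{F}).
\end{equation}
Call a prime $\q \notin S$ \emph{admissible} if $\Nm\q \not\equiv 1 \pmod{p}$,
if $\Frob_{\q}$ is diagonalizable on $\g$ with eigenvalues in $\F_{p}$, and if
$\Nm\q$ occurs exactly once among these eigenvalues. We assume that admissible
primes exist. This is automatic if $n=2$ and $F=\Q$, or if
$[F(\mu_{p}):F] \geq 5n$ (Remark~\ref{rmk:exist}). At an admissible prime,
$\rhob(\Frob_{\q})$ has a unique pair of eigenvalues with
$\alpha/\beta = \Nm\q$. A deformation is \emph{special} at $\q$ if the
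eigenvalues lifting $\alpha$ and $\beta$ still have ratio $\Nm\q$. For $n=2$
this is Ramakrishna's condition \cite{Ramakrishna}, which corresponds to
newforms that are Steinberg at $\q$.

A \emph{level} is a squarefree product $M$ of admissible primes. Densities of
sets of levels are natural densities within the set of all levels, ordered by
norm. Let $R_{M}$ be the universal ring for deformations of $\rhob$ that are
unramified outside $S$ and $M$ and special at the primes dividing $M$. No
condition is imposed at $S$. Instead we keep track of what happens there: a
\emph{marked ring} is a ring together with a deformation of $\rhob|_{G_{v}}$
for each $v \in S$, and $R_{M}$ is marked by its universal deformation.

Let $\Lambda$ be the completed tensor product of the universal lifting rings of
the $\rhob|_{G_{v}}$ for $v \in S$, and put $s = (n^{2}-1)\cdot\#S$. Define a
random marked ring
\[\RR_{m} := \Lambda[[x_{1},\ldots,x_{m}]]/(f_{1},\ldots,f_{m+s}),\]
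where the $f_{i}$ are drawn independently from Haar measure on the maximal
ideal.

\begin{mainthm}
For every $j \geq 1$ and every finite marked ring $A$, the set of levels $M$
with $R_{M}/\m^{j} \cong A$ has density
\[\lim_{m \to \infty} \PP\bigl(\RR_{m}/\m^{j} \cong A\bigr).\]
For each $j$ these densities have sum $1$.
\end{mainthm}

A \emph{local condition} is a proper ideal $\A$ of $\Lambda$ whose zero locus
is stable under conjugation. It defines a quotient $R_{M}(\A)$ of $R_{M}$. The
theorem has the following consequences, in the manner of Kleiman and Bertini.

\begin{maincor}
Let $\A$ be a local condition.
\begin{enumerate}
\item One has $\dim R_{M}(\A) = \max(\dim \Lambda/\A - s,\,0)$ for a set of
levels of density one.
\item Suppose that $\Lambda/\A$ is a power series ring over $W$ in $s+d$
variables, with $d \geq 0$. Then the unobstructed levels have density
$\prod_{i > d}(1-\kappa^{-i})$. For a set of levels of density one, $R_{M}(\A)$
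is a flat complete intersection of relative dimension $d$ that is regular away
from its closed point. It is then a normal domain if $d \geq 1$, and factorial
if $d \geq 3$.
\end{enumerate}
\end{maincor}

These are statements about almost all levels. We prove nothing about any
particular level, so Mazur's conjecture for a given deformation problem remains
open. The method also needs levels with many prime factors. At prime level one
meets the self-linking of a prime, as in \cite{KLR,FIMR}, which we cannot
control.

Ramakrishna \cite{Ramakrishna} used admissible primes to construct particular
unobstructed levels. The published statistical work that we know concerns
tangent spaces. Ray and Weston \cite{RW} relate the smoothness of the flat
deformation rings of elliptic curves to a Cohen--Lenstra heuristic whose
constant is our density for $d=0$. Uttenthal \cite{Uttenthal} finds densities
of Selmer ranks for an even mod $3$ representation. Selmer ranks under varying
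local conditions are studied in \cite{KMR}. The model $\RR_{m}$ is the analogue
for rings of the random presentations of \cite{FW,BE}.

In Section~\ref{s2} we reduce the theorem to counting surjections from $R_{M}$
to finite rings. This is the method of moments for random algebraic objects;
compare \cite{SW}. In Section~\ref{s3} we express the lifting of a deformation
along a small extension as a linear system whose coefficients are linking
numbers of primes. Section~\ref{s4} supplies the analytic estimates. The use of
boxes and bilinear sums there comes from work on Selmer groups in twist
families \cite{HB,Smith}, and the amplified large sieve follows \cite{DK}. The
count is made in Section~\ref{s5}. Its main point is that a deformation to a
finite ring is typically unramified at a positive proportion of the primes
dividing $M$. These primes can be varied without changing the deformation, and
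this randomizes the obstruction to lifting it one step further. We end with
examples in Section~\ref{s6}.

\subsection*{Notation}

We write $G_{S}$ and $G_{SM}$ for the Galois groups of the maximal extensions
of $F$ unramified outside $S$, and outside $S$ and $M$. We write $\omega(M)$
for the number of primes dividing $M$. Put $\g^{*} = \Hom_{k}(\g,k(1))$, and
let $\langle\cdot,\cdot\rangle_{v}$ be the $k$-valued local Tate pairing. We
use the Poitou--Tate theorems and the Greenberg--Wiles formula as in
\cite[Sections 8.6 and 8.7]{NSW}. Let $K$ be the extension of $F$ cut out by
$\g$ and $\mu_{p}$. Fix a non-trivial additive character $\psi$ of $k$.

\section{Deformation rings} \label{s2}

\subsection{Marked rings}

Let $\CC$ be the category of complete noetherian local $W$-algebras with
residue field $k$. For $A$ in $\CC$ put
$\Gamma(A) = \ker(\SL_{n} A \to \SL_{n} k)$. Since $p \nmid n$, a deformation
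to $A$ is a $\Gamma(A)$-conjugacy class of liftings with determinant $\delta$.

A marked ring is a ring $A$ in $\CC$ together with deformations $r_{v}$ of
$\rhob|_{G_{v}}$ to $A$, for $v \in S$. A morphism of marked rings is a
morphism in $\CC$ that carries one marking to the other, and $\Sur(R,A)$ is the
set of surjective morphisms. Quotients of marked rings are marked, and so are
$\Lambda$-algebras. If $A$ is finite, let $Z(r_{v})$ be the centralizer in
$\Gamma(A)$ of a lifting in the class $r_{v}$, and put
\[z(A) = \prod_{v \in S} \# Z(r_{v}).\]
Exactly $(\#\m_{A})^{s}/z(A)$ homomorphisms $\Lambda \to A$ induce the marking
of $A$.

A local condition is a proper ideal $\A \subseteq \Lambda$ such that
$\Hom(\Lambda/\A,A)$ is stable under $\Gamma(A)^{S}$ for all $A$. For a marked
ring $R$ we put $R(\A) = R/\A R$, using any map $\Lambda \to R$ that induces
the marking. The ring $R(\A)/\m^{j}$ depends only on the marked ring
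$R/\m^{j}$.

\subsection{Random rings}

Put $P_{m} = \Lambda[[x_{1},\ldots,x_{m}]]$, and let $J_{m}$ be its ideal
$\m_{\Lambda}P_{m} + (x_{1},\ldots,x_{m})^{2}$. Modulo $J_{m}$ the $f_{i}$
define a uniformly random $(m+s) \times m$ matrix over $k$. Let $\mu_{u}$ be
the law of $\RR_{u}$ conditioned on the vanishing of this matrix.

\begin{lemma} \label{lemma:limit}
The law of $\RR_{m}$ converges in total variation to a probability law $\mu$
that is a mixture of the $\mu_{u}$. For every finite marked ring $A$,
\[\EE\,\#\Sur(\RR_{m},A) \leq z(A)^{-1} \quad\text{and}\quad
\lim_{m \to \infty} \EE\,\#\Sur(\RR_{m},A) = z(A)^{-1}.\]
\end{lemma}
\begin{proof}
Condition on the matrix having rank $m-u$. After linear changes of the $f_{i}$
and the $x_{i}$, we may assume that $f_{i}$ is Haar-random in $x_{u+i} + J_{m}$
for $i \leq m-u$, and in $J_{m}$ for $i > m-u$. The quotient of $P_{m}$ by the
first $m-u$ equations is $P_{u}$, and $J_{m}$ maps onto $J_{u}$. The
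conditional law is therefore $\mu_{u}$. The law of the corank $u$ converges to
a probability law as $m \to \infty$, and this gives $\mu$.

There are $(\#\m_{A})^{m+s}/z(A)$ morphisms $P_{m} \to A$, and the proportion
that are surjective tends to $1$. A surjective one kills all the $f_{i}$ with
probability $(\#\m_{A})^{-m-s}$.
\end{proof}

\begin{lemma} \label{lemma:moments}
Fix $j \geq 1$, a finite marked ring $A$, and $\epsilon > 0$. There are a
finite set $\mathcal{T}$ of finite marked rings and an $\epsilon' > 0$ with the
following property. If $R$ is a random marked ring such that
$|\EE\,\#\Sur(R,B) - z(B)^{-1}| < \epsilon'$ for all $B \in \mathcal{T}$, then
\[\bigl|\PP(R/\m^{j} \cong A) - \mu(R/\m^{j} \cong A)\bigr| < \epsilon.\]
\end{lemma}
\begin{proof}
We may assume that $\m_{A}^{j}=0$. For $\phi \in \Sur(R,A)$ with kernel $J$,
let $e_{\phi}$ be the dimension of $J/(\m J + \m^{j})$. Then $\phi$ induces an
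isomorphism $R/\m^{j} \cong A$ if and only if $e_{\phi}=0$. Put
\[N_{t}(R) = \sum_{\phi} \gb{e_{\phi}}{t},\]
where the bracket is the number of subspaces of codimension $t$ in
$k^{e_{\phi}}$. Such a subspace determines a factorization $R \to B \to A$ with
$\#B = \kappa^{t}\#A$. Hence $N_{t}(R)$ is a finite linear combination of the
numbers $\#\Sur(R,B)$, with coefficients independent of $R$.

For $e \geq 1$, induction on $T$ gives
\[\sum_{t=0}^{T} (-1)^{t}\kappa^{t(t-1)/2}\gb{e}{t} =
(-1)^{T}\kappa^{T(T+1)/2}\gb{e-1}{T},\]
and $\gb{e-1}{T} \leq \gb{e}{T+1}$. Therefore
\begin{equation} \label{eq:bonf}
\Bigl|\#\Aut(A) \cdot 1_{R/\m^{j} \cong A} -
\sum_{t=0}^{T} (-1)^{t}\kappa^{t(t-1)/2}N_{t}(R)\Bigr| \leq
\kappa^{T(T+1)/2}N_{T+1}(R).
\end{equation}

We now bound $\EE N_{t}(\RR_{m})$. The kernel $J$ of a surjection
$P_{m} \to A$ has at most $m+C$ generators, with $C$ independent of $m$.
Indeed, a bounded number of the $x_{i}$ generate $A$ over $\Lambda$, and after
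a change of variables the others lie in $J$. Conditioned on lying in $J$, the
$f_{i}$ are uniform in $J/(\m J+\m^{j})$. Hence
\[\EE N_{t}(\RR_{m}) \leq \gb{m+C}{t}\kappa^{-t(m+s)} \leq 4\kappa^{t(C-t)}.\]
Choose $T$ such that $\kappa^{T(T+1)/2}\cdot 4\kappa^{(T+1)(C-T-1)}$ is less
than $\epsilon/4$, and let $\mathcal{T}$ consist of the rings that occur in
$N_{0},\ldots,N_{T+1}$. The lemma follows on taking expectations in
(\ref{eq:bonf}), for $R$ and for $\RR_{m}$ with $m \to \infty$.
\end{proof}

The next lemma is a local Bertini theorem. The use of $p^{\text{th}}$ powers in
its proof is taken from \cite{Poonen}.

\begin{lemma} \label{lemma:bertini}
Let $P = W[[x_{1},\ldots,x_{t}]]$ with $t = N+d$ and $d \geq 0$, and let
$f_{1},\ldots,f_{N}$ be independent Haar-random elements of $\m_{P}$. Almost
surely, the $f_{i}$ and the $N \times N$ minors of
$(\partial f_{i}/\partial x_{j})$ have no common zero on $\Spec P - \{\m_{P}\}$.
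\end{lemma}
\begin{proof}
Let $U$ be either $\Spec P[1/p]$ or the punctured spectrum of $P/p$. In both
cases $\dim U \leq t$. Replace $f_{i}$ by
$f_{i} + u_{i0} + \sum_{j \geq 1} u_{ij}x_{j}$, where the $u_{ij}$ are
independent. In the first case take them Haar-random in $pW$. In the second
case take them to be $p^{\text{th}}$ powers of Haar-random elements of
$\m_{P}$. The law of $(f_{i})$ is unchanged, and on $U$ the Jacobian matrix
becomes $(\partial f_{i}/\partial x_{j} + u_{ij})$. For each $\p \in U$, the
image of $u_{ij}$ in $P/\p$ takes any given value with probability zero.

Fix the original $f_{i}$ and regard the $u_{ij}$ as indeterminates. The common
zero locus in $U \times \mathbf{A}^{N(t+1)}$ is then isomorphic to the product
of $U$ and the scheme of $N \times t$ matrices of rank less than $N$. Its
dimension is at most $t + Nt - (d+1) = N(t+1)-1$. Substitute the random values
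of the $u_{ij}$ one at a time. Almost surely each substitution defines a
hypersurface containing no irreducible component of the current locus, so it
lowers the dimension. After $N(t+1)$ steps the locus is empty.
\end{proof}

\subsection{Galois cohomology} \label{s23}

We use the following theorem of Dorobisz \cite{Dorobisz} and
Eardley--Manoharmayum \cite{EM}: if $p \geq 7$ and $A$ is in $\CC$, then the
inclusion $\SL_{n}A \to \GL_{n}A$ is the universal deformation of
$\SL_{n}A \to \GL_{n}k$. The case $A=k$ gives $H^{1}(\SL_{n}k,\g)=0$.

\begin{lemma} \label{lemma:modules}
The $\F_{p}[G_{F}]$-modules $\g$ and $\g^{*}$ are irreducible, non-trivial and
not isomorphic. Restriction to $G_{K}$ is injective on $H^{1}(G_{F},\g)$ and on
$H^{1}(G_{F},\g^{*})$.
\end{lemma}
\begin{proof}
The group $\Gal(K/F) \subseteq \PGL_{n}k \times \F_{p}^{\times}$ has commutator
subgroup $\PSL_{n}k$, of index prime to $p$. As a module for this subgroup,
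$\g$ is absolutely irreducible over $k$, and its Frobenius twists are pairwise
non-isomorphic. It is therefore irreducible over $\F_{p}$, with endomorphism
ring $k$. An isomorphism $\g \to \g^{*} \cong \g(1)$ would thus be a scalar,
which is impossible as $\mu_{p} \not\subseteq F$. The last assertion follows
from inflation-restriction and the vanishing of $H^{1}(\SL_{n}k,\g)$.
\end{proof}

Call a deformation to a finite ring $A$ \emph{full} if it is not defined over a
proper $W$-subalgebra of $A$. Equivalently, its classifying map is surjective.

\begin{lemma} \label{lemma:full}
If $\rho$ is a full deformation to $A$, then
$\rho([G_{F},G_{F}]) = \SL_{n}A$.
\end{lemma}
\begin{proof}
This is clear for $A=k$. Otherwise let $I \cong k$ be a minimal ideal of $A$
and put $A' = A/I$. By induction the group $H = \rho([G_{F},G_{F}])$ maps onto
$\SL_{n}A'$. The kernel is a submodule of $\g \otimes I$, so it suffices to
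show that it is non-zero.

Suppose that it is zero. By the theorem quoted above, after conjugation we have
$H = \SL_{n}f(A')$ for a ring section $f : A' \to A$. Write
$\rho(\gamma) = f(\rho(\gamma) \bmod I)(1+X)$. Then $1+X$ normalizes $H$, and
its commutators with $H$ lie in the kernel, so they are trivial. Thus $X$ is
scalar, and $X=0$ because the determinant is $\delta$. So $\rho$ is defined
over $f(A')$, a contradiction.
\end{proof}

By Lemma~\ref{lemma:modules} and the Chebotarev density theorem, we can enlarge
$S$ to a set $S'$, by adding primes that split completely in $K$, so that
\begin{equation} \label{eq:sha}
\Sha^{1}(G_{S'},\g) = \Sha^{1}(G_{S'},\g^{*}) = 0.
\end{equation}
The added primes are not admissible, so the set of levels does not change.
Being unramified at them is a local condition for $S'$. It recovers $R_{M}$,
and it replaces $\Lambda$ by a power series ring over $\Lambda$ in $s'-s$
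variables, where $s' = (n^{2}-1)\cdot\#S'$. Imposing it on the model $\RR_{m}$
for $S'$ gives the model $\RR_{m+s'-s}$ for $S$. Hence the theorem and its
corollary for $S'$ imply the same statements for $S$.

Until Section~\ref{s6} we assume that (\ref{eq:sha}) holds for $S$. Then
$\Sha^{2}(G_{SM},\g)=0$ for every $M$, and the Greenberg--Wiles formula gives
\begin{equation} \label{eq:gw}
\#H^{1}(G_{S},\g) = \prod_{v \in S} \frac{\#H^{1}(G_{v},\g)}{\#H^{0}(G_{v},\g)}.
\end{equation}

\section{Local invariants} \label{s3}

\subsection{Special liftings}

Whether $\q$ is admissible depends only on its Frobenius class in $\Gal(K/F)$.
We call the elements of these classes admissible too. Fix a representative $g$
of each admissible class, and let $E_{g}$ be its fixed field. The order of $g$
divides $p-1$.

For each admissible $\q$ choose a decomposition group $G_{\q}$ with a Frobenius
element $\sigma$ that maps to one of these $g$, and choose a generator $\tau$
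of tame inertia. Then $G_{\q}$ is also the decomposition group of a prime
$\p_{\q}$ of $E_{g}$ of degree one over $\q$. Put $q = \Nm\q$.

\begin{remark} \label{rmk:exist}
Let $H \subseteq \F_{p}^{\times}$ be the group of $n^{\text{th}}$ powers in
$\Gal(F(\mu_{p})/F)$. Then $\Gal(K/F)$ contains $\PSL_{n}k \times H$. For
$a,b \in H$, the element $(\diag(a,1,b,\ldots,b),a)$ is admissible if
$a \neq \pm 1$ and, when $n>2$, $b \notin \{1,a,a^{-1},a^{2}\}$. This gives the
existence statement of the introduction.
\end{remark}

The eigenvalues $\alpha = q\beta$ and $\beta$ of $\rhob(\sigma)$ are simple,
and they lie in $k$ because the pair is unique. Let $\rho$ be a lifting of
$\rhob|_{G_{\q}}$ to $A$. By Hensel's lemma there is a $\rho(\sigma)$-stable
decomposition $A^{n} = L_{\alpha} \oplus L_{\beta} \oplus L'$, where
$L_{\alpha}$ and $L_{\beta}$ are lines with eigenvalues $\tilde{\alpha}$ and
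$\tilde{\beta}$ lifting $\alpha$ and $\beta$. Put
\[y_{\q}(\rho) = \tilde{\alpha}/\tilde{\beta} - q \in \m_{A}.\]
Thus $\rho$ is special if and only if $y_{\q}(\rho)=0$.

\begin{lemma} \label{lemma:local}
One has $\rho(\tau) \in 1 + \m_{A}\Hom(L_{\beta},L_{\alpha})$. In particular
$y_{\q}(\rho)$ does not depend on $\sigma$. A special lifting lifts to a
special lifting along any surjection in $\CC$.
\end{lemma}
\begin{proof}
The lifting is tame, and $\sigma\tau\sigma^{-1} = \tau^{q}$. We may assume that
$A$ is finite. Let $\nu$ generate $\Hom(L_{\beta},L_{\alpha})$, and let $I$ be
a minimal ideal. By induction $\rho(\tau) = 1 + t\nu + X$, where $t \in \m_{A}$
and $X$ has entries in $I$ and lies in the sum of the other blocks. The
relation gives $(\Ad\rhob(\sigma) - q)X=0$. This operator is invertible on the
other blocks, so $X=0$.

For the last assertion, lift $\rho(\sigma) =
\diag(q\tilde{\beta},\tilde{\beta},B)$ and $\rho(\tau) = 1+t\nu$ to matrices of
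the same shape, and correct the determinant by a scalar.
\end{proof}

Fix a generator $\nu_{\q}$ of the $q$-eigenline of $\sigma$ on $\g$. Let
$P_{\alpha}$ and $P_{\beta}$ be the eigenprojectors of $\rhob(\sigma)$. For
$c \in H^{1}(G_{\q},\g)$ define $t_{\q}(c)$ and $y_{\q}(c)$ in $k$ by
\[c(\tau) = t_{\q}(c)\nu_{\q}, \qquad
y_{\q}(c) = q\tr\bigl((P_{\alpha}-P_{\beta})c(\sigma)\bigr).\]
Then $t_{\q}$ identifies $H^{1}(G_{\q},\g)$ modulo unramified classes with $k$,
while $y_{\q}$ is non-zero on unramified classes. If $I \cong k$ is a minimal
ideal of $A$ and we regard $c$ as taking values in $\g \otimes I$, then
\begin{equation} \label{eq:y}
y_{\q}\bigl((1+c)\rho\bigr) = y_{\q}(\rho) + y_{\q}(c).
\end{equation}
By local duality, the unramified classes $c^{*} \in H^{1}(G_{\q},\g^{*})$ form
a line, with a coordinate $y_{\q}^{*}$ such that
$\langle c,c^{*}\rangle_{\q} = t_{\q}(c)y_{\q}^{*}(c^{*})$. The numbers
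$y_{\q}(c)$ and $y_{\q}^{*}(c^{*})$ are obtained by applying non-zero
$g$-invariant linear forms to $c(\sigma)$ and $c^{*}(\sigma)$.

\subsection{Linking numbers}

By (\ref{eq:sha}) and Poitou--Tate duality, for each admissible $\q$ we can
choose classes
\[c_{\q} \in H^{1}(G_{S\q},\g), \qquad c_{\q}^{*} \in H^{1}(G_{S\q},\g^{*})\]
such that $t_{\q}(c_{\q})=1$, and such that
$\langle c,c_{\q}^{*}\rangle_{\q} = y_{\q}(c)$ for all unramified local classes
$c$. Both classes are ramified at $\q$. Every element of $H^{1}(G_{SM},\g)$ can
be written uniquely as
\begin{equation} \label{eq:basis}
c = h + \sum_{\q \mid M} t_{\q}c_{\q}, \qquad h \in H^{1}(G_{S},\g), \quad
t_{\q} \in k.
\end{equation}
Define $\lk(\q,\q') = y_{\q}(c_{\q'})$. For $\q \neq \q'$, global reciprocity
gives
\begin{equation} \label{eq:recip}
\lk(\q',\q) = -y_{\q}^{*}(c_{\q'}^{*}) -
\sum_{v \in S} \langle c_{\q},c_{\q'}^{*}\rangle_{v}.
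\end{equation}
The \emph{type} of $\q$ consists of the element $g$, the two linear forms that
define $y_{\q}$ and $y_{\q}^{*}$, and the restrictions of $c_{\q}$ to the
places in $S$. There are finitely many types.

\begin{lemma} \label{lemma:char}
Fix a type and a non-zero pair $(a,b) \in k^{2}$. For each admissible $\q'$
there are a root of unity $\zeta_{\q'}$ and a character $\chi_{\q'}$ of
$G_{E_{g}}$ such that
\[\psi\bigl(a\lk(\q,\q') + b\lk(\q',\q)\bigr) = \zeta_{\q'}\chi_{\q'}(\p_{\q})\]
for all $\q \neq \q'$ of the given type. The character $\chi_{\q'}$ factors
through the extension of $K$ cut out by $c_{\q'}$ and $c_{\q'}^{*}$, and it is
ramified at some prime above $\q'$.
\end{lemma}
\begin{proof}
Let $y$ and $y^{*}$ be the linear forms of the type. They are
$G_{E_{g}}$-invariant, so
\[\chi_{\q'}(\gamma) = \psi\bigl(a\,y(c_{\q'}(\gamma)) -
b\,y^{*}(c_{\q'}^{*}(\gamma))\bigr)\]
is a character. The formula follows from (\ref{eq:recip}). The images under
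$(c_{\q'},c_{\q'}^{*})$ of the inertia groups above $\q'$ generate an
$\F_{p}[G_{F}]$-submodule of $\g \oplus \g^{*}$ with both projections non-zero.
By Lemma~\ref{lemma:modules} it is all of $\g \oplus \g^{*}$, so $\chi_{\q'}$
is non-trivial on one of these groups.
\end{proof}

\subsection{Small extensions}

\begin{lemma} \label{lemma:lift}
Let $A$ be a finite marked ring, let $I \cong k$ be a minimal ideal, and put
$A' = A/I$. Let $\rho'$ be a deformation to $A'$ that induces the marking of
$A'$. Assume that the primes outside $S$ at which $\rho'$ ramifies divide a
level $M$, and that $\rho'$ is special at these primes.
\begin{enumerate}
\item There is a lifting $\rhot$ of $\rho'$ to $A$ that has the same ramified
primes outside $S$.
\item The deformations above $\rho'$ that factor through $G_{SM}$ are the
$(1+c)\rhot$, for unique classes $c \in H^{1}(G_{SM},\g)$.
\item The deformation $(1+c)\rhot$ induces the marking of $A$ if and only if
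$(c|_{G_{v}})_{v \in S}$ lies in a certain coset of a subgroup
$U \subseteq \bigoplus_{v \in S} H^{1}(G_{v},\g)$. This subgroup has index
$\#H^{1}(G_{S},\g) \cdot z(A)/z(A')$.
\end{enumerate}
\end{lemma}
\begin{proof}
The obstruction to lifting $\rho'$ without new ramification vanishes locally.
At $S$ this is because the marking lifts, and at the other ramified primes it
follows from Lemma~\ref{lemma:local}. Since $\Sha^{2}$ vanishes, this proves
(1). Part (2) is standard, as $\rhob$ is absolutely irreducible.

For (3), let $r_{v}$ and $r_{v}'$ be the markings at $v$. The liftings of
$\rho'|_{G_{v}}$ form a torsor under the group of cocycles, which has order
$\#H^{1}(G_{v},\g)\cdot\#\g/\#H^{0}(G_{v},\g)$. The preimage in $\Gamma(A)$ of
$Z(r_{v}')$ acts on this torsor by translations. The liftings in the class
$r_{v}$ form one orbit, of size $\#\g \cdot \#Z(r_{v}')/\#Z(r_{v})$. Now take
the product over $v$ and apply (\ref{eq:gw}).
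\end{proof}

We also record the usual presentation of the global ring over the local rings
\cite{Boeckle,Kisin1}, in the form that we need.

\begin{lemma} \label{lemma:pres}
For every level $M$ and every local condition $\A$, there are an $m \geq 0$ and
an isomorphism
\[R_{M}(\A)[[X_{1},\ldots,X_{s}]] \cong
(\Lambda/\A)[[x_{1},\ldots,x_{m}]]/(f_{1},\ldots,f_{m}).\]
\end{lemma}
\begin{proof}
It suffices to treat $\A=0$. Choose a lifting in the class of the universal
deformation. The ring on the left represents deformations together with an
element of $\Gamma(A)^{S}$, and conjugating the local restrictions by this
element makes it a $\Lambda$-algebra. Let
\[\Phi : H^{1}(G_{SM},\g) \to \bigoplus_{v \in S} H^{1}(G_{v},\g) \oplus
k^{\omega(M)}\]
be given by restriction and the $y_{\q}$. The relative tangent space has
dimension $m = \dim\ker\Phi + \sum_{v \in S}\dim H^{0}(G_{v},\g)$. Global
liftings exist as in Lemma~\ref{lemma:lift}(1), so the obstructions to lifting
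over $\Lambda$ lie in the cokernel of $\Phi$. By (\ref{eq:gw}) and
(\ref{eq:basis}) this cokernel also has dimension $m$. The lemma follows as in
\cite[Section 1.6]{Mazur}.
\end{proof}

\section{Boxes of levels} \label{s4}

Fix an integer $n_{0} \geq (\#\g)^{2}$. Call an extension $L/K$ \emph{bounded}
if $L$ is Galois over $F$ and $\Gal(L/K)$ is a $p$-group of order at most
$n_{0}$. Let $X$ be large and put
\[\LL = \log\log X, \qquad \theta = \exp(-\LL^{3}), \qquad Y = \exp(\LL^{5}),
\qquad Y_{1} = \exp(\LL^{13}).\]
Implied constants, and constants denoted by $C$, may depend on $\rhob$, $S$ and
$n_{0}$. A quantity is \emph{negligible} if it is $O((\log X)^{-B})$ for every
$B$.

\subsection{A large sieve}

Let $E$ be one of the fields $E_{g}$. Let $\XX_{E}$ be the set of irreducible
characters of the groups $\Gal(L/E)$ with $L/K$ bounded. For such a character
write $\chi(\p)$ for $\chi(\Frob_{\p})$, and put $\chi(\p)=0$ if $\chi$
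ramifies at $\p$.

An extension of a cyclic group of order dividing $p-1$ by a $p$-group is
supersolvable, so its irreducible characters are monomial
\cite[Theorem 16]{Serre2}. Hence for distinct $\chi,\chi' \in \XX_{E}$ the
Artin $L$-function $L(s,\chi\bar{\chi}')$ is a product of entire Hecke
$L$-functions, over fields of bounded degree.

\begin{lemma} \label{lemma:sieve}
Let $Y_{1} \leq Z \leq X$ and $Y \leq Z' \leq X$. Let $|a(\p)| \leq 1$ for the
primes $\p$ of $E$ with $Z < \Nm\p \leq 2Z$. There are at most $(Z')^{1/4}$
characters $\chi \in \XX_{E}$ whose conductor has norm at most
$Q = (Z')^{\LL^{2}}$ and which satisfy
\[\Bigl|\sum_{\p} a(\p)\chi(\p)\Bigr| > \theta Z.\]
\end{lemma}
\begin{proof}
Suppose that there are $R$ such characters. Extend $\p \mapsto \chi(\p)$ to a
completely multiplicative function $\chi^{\flat}$ on ideals, taking it to be
zero at primes of norm below a large constant.

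For $\chi \neq \chi'$, the Dirichlet series of
$\chi^{\flat}\overline{\chi'^{\flat}}$ is $L(s,\chi\bar{\chi}')$ times a
function that is holomorphic and $O(Q^{C})$ on $\mathrm{Re}(s) \geq 3/4$. The
convexity bound and a contour shift give
\[\sum_{\n} \chi^{\flat}(\n)\overline{\chi'^{\flat}(\n)}e^{-\Nm\n/N} \ll
Q^{C}N^{3/4}.\]
For $\chi=\chi'$ the same sum is $O(N(\log N)^{C})$. By duality, for any
coefficients $b_{\n}$,
\[\sum_{\chi}\Bigl|\sum_{\Nm\n \leq N} b_{\n}\chi^{\flat}(\n)\Bigr|^{2} \ll
\bigl(N(\log N)^{C} + RQ^{C}N^{3/4}\bigr)\sum_{\n}|b_{\n}|^{2}.\]
Apply this to the $j^{\text{th}}$ power of the sum over primes, with
$N = (2Z)^{j}$. Then $\sum|b_{\n}|^{2} \leq j!\,(CZ)^{j}$, and we obtain
\[R \leq B\bigl((\log N)^{C} + RQ^{C}N^{-1/4}\bigr), \qquad
B = (Cj/\theta^{2})^{j}.\]

Take $j$ minimal with $Z^{j/8} \geq Q^{C}$, so that
$j \ll 1 + \LL^{-11}\log Z'$. Then $B \leq Z^{j/16}$, and the last term can be
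absorbed on the left. Hence
\[\log R \ll j\LL^{3} \ll \LL^{3} + \LL^{-8}\log Z',\]
which is $o(\log Z')$.
\end{proof}

\subsection{Equidistribution}

Cover $(Y_{1},X]$ by consecutive intervals $(Z,Z(1+\varepsilon)]$, where
$\varepsilon = (\log X)^{-3}$. Call a prime $\q' \notin S$ of $F$ with
$Y < \Nm\q' \leq 2X$ \emph{exceptional} if there is a character $\chi$, in one
of the sets $\XX_{E}$, such that
\begin{itemize}
\item $\chi$ ramifies above $\q'$ and its conductor has norm at most
$(\Nm\q')^{\LL^{2}/2}$;
\item $|\sum \chi(\p)| > \theta Z$, the sum being over the primes with norm in
one of the intervals $(Z,Z(1+\varepsilon)]$.
\end{itemize}
There are $O((\log X)^{4})$ intervals. A character whose conductor has norm at
most $(Z')^{\LL^{2}}$ ramifies above $O(\LL^{2})$ primes of norm greater than
$Z'$. By Lemma~\ref{lemma:sieve}, there are thus at most $(Z')^{1/2}$
exceptional primes with norm in $(Z',2Z']$.

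Let $\eta \in (0,1)$ be the density of the admissible primes. A \emph{box} is a
set of levels
\[\BB = \{M_{0}\q_{1}\cdots\q_{r} \,;\, \q_{i} \in \PR_{i}\}\]
of the following form. The level $M_{0}$ is a product of at most $\LL^{1/2}$
non-exceptional primes of norm at most $Y_{1}$. The sets
$\PR_{1},\ldots,\PR_{r}$ consist of all non-exceptional admissible primes with
norm in $r$ distinct intervals $(Z_{i},Z_{i}(1+\varepsilon)]$. Finally,
$r \geq \eta\LL/3$ and $r + \omega(M_{0}) \leq 2\LL$. Distinct boxes are
disjoint. We give $\BB$ the uniform measure, so that the $\q_{i}$ are
independent.

\begin{lemma} \label{lemma:boxes}
The boxes consisting of levels of norm at most $X$ contain a proportion
$1-o(1)$ of all such levels.
\end{lemma}
\begin{proof}
For $z \in \{1/2,1,2\}$, the Landau--Selberg--Delange method (see
\cite{Serre1}) gives
\[\sum_{\Nm M \leq X} z^{\omega(M)} \sim c_{z}X(\log X)^{\eta z - 1}\]
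with $c_{z} > 0$. Hence almost all levels satisfy
$\eta\LL/2 \leq \omega(M) \leq 2\LL$. The case $z=1$ shows that the mean number
of prime factors of norm at most $Y_{1}$ is $O(\log\LL)$.

There are $O(XY^{-1/2})$ ideals of norm at most $X$ with an exceptional prime
factor, and $O(\varepsilon\LL X)$ with two prime factors in the same interval.
Both numbers are $o(X/\log X)$. Finally, a box that contains levels on both
sides of $X$ contains only levels of norm $X(1+o(1))$.
\end{proof}

In the rest of this section $\BB$ is a box, and all estimates are uniform in
$\BB$. Call an element of $\Gal(L/F)$ admissible if its image in $\Gal(K/F)$ is
admissible.

\begin{lemma} \label{lemma:cheb}
Let $M \in \BB$, and let $L/K$ be a bounded extension that is unramified over
$F$ outside $S$ and $M$. Let $\mathcal{D}$ be a conjugation-stable set of
admissible elements of $\Gal(L/F)$. For each $i$, the proportion of
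$\q \in \PR_{i}$ with $\Frob_{\q} \in \mathcal{D}$ differs negligibly from the
proportion of admissible elements that lie in $\mathcal{D}$. Moreover
$\#\PR_{i} \gg \varepsilon Z_{i}/\log X$.
\end{lemma}
\begin{proof}
Put $Z=Z_{i}$. As $\PR_{i}$ omits at most $Z^{1/2}$ admissible primes, it
suffices to show that the interval contains
\[\frac{\#\mathcal{D}}{[L:F]}\bigl(\Li(Z(1+\varepsilon)) - \Li(Z)\bigr) +
O(\theta Z)\]
primes with Frobenius in $\mathcal{D}$. We may assume that $\mathcal{D}$ lies
over the class of a single $g$. Each prime $\q$ in that class lies below the
same number of primes of $E=E_{g}$ of degree one with Frobenius $g$. Expanding
in characters of $\Gal(L/E)$, we are reduced to the prime ideal theorem for $E$
and the bound $\sum\chi(\p) \ll \theta Z$ for each non-trivial irreducible
$\chi$.

Let $\q'$ be a prime of largest norm among the divisors of $M$ above which
$\chi$ ramifies. If $\Nm\q' > Y$, then the conductor of $\chi$ has norm at most
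$(\Nm\q')^{C\LL}$. The bound then holds because $\q'$ is not exceptional.

Suppose that $\Nm\q' \leq Y$, or that there is no such $\q'$. Let $L_{\chi}$ be
the compositum of $K$ and the field cut out by $\chi$. Its discriminant has
logarithm $O(\LL^{6})$, while $\log Z \geq \LL^{13}$. The effective Chebotarev
theorem \cite[Theorem 1.3]{LO} therefore applies to $L_{\chi}/E$. Its error
term is $O(Z^{\beta_{0}} + Z\exp(-c\sqrt{\log Z}))$, where $c>0$ and
$\beta_{0}$ is a possible simple real zero of the zeta function of $L_{\chi}$.
By \cite[Theorem 3]{Stark}, such a zero is a zero of the zeta function of a
subfield of $L_{\chi}$ of degree at most $2$ over $E$. This subfield lies in
$K$, since $[L_{\chi}:K]$ is odd. So $\beta_{0}$ is bounded away from $1$, and
the error is $O(\theta Z)$.
\end{proof}

\begin{lemma} \label{lemma:bilinear}
Let $i \neq j$, let $(a,b) \in k^{2}$ be non-zero, and let $f_{1},f_{2}$ be
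functions of absolute value at most $1$. Then
\[\EE\, f_{1}(\q_{i})f_{2}(\q_{j})\,
\psi\bigl(a\lk(\q_{i},\q_{j}) + b\lk(\q_{j},\q_{i})\bigr) \ll \theta^{1/2}.\]
\end{lemma}
\begin{proof}
We may assume that $f_{1}$ is supported on primes of one type. For fixed
$\q_{j}$, Lemma~\ref{lemma:char} identifies the sum over $\q_{i}$ with
$\sum f_{1}(\q)\chi_{\q_{j}}(\p_{\q})$, up to a root of unity. The characters
$\chi_{\q_{j}}$ lie in $\XX_{E}$ and have conductors of norm $O(Z_{j}^{C})$.
They are distinct, because they ramify above different primes. By
Lemma~\ref{lemma:sieve} the sum is at most $\theta Z_{i}$ for all but
$Z_{j}^{1/4}$ values of $\q_{j}$. Now divide by $\#\PR_{i}\cdot\#\PR_{j}$.
\end{proof}

For a level $D$ put
\[\Sel(D) = \{c \in H^{1}(G_{SD},\g) \,;\, y_{\q}(c)=0 \text{ for all }
\q \mid D\}.\]
The next lemma uses only the off-diagonal linking numbers. This is in the
spirit of the universality results of \cite{Wood}.

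\begin{lemma} \label{lemma:selmer}
Outside a negligible proportion of $M \in \BB$, one has
$\dim \Sel(D) \ll \LL^{2/3}$ for every divisor $D$ of $M$.
\end{lemma}
\begin{proof}
In the notation of (\ref{eq:basis}), the classes in $\Sel(D)$ with $h=0$ and
with $t_{\q}=0$ for $\q \mid M_{0}$ form a subspace of codimension
$O(\LL^{1/2})$. This subspace lies in the kernel of a principal submatrix of
$(\lk(\q_{i},\q_{j}))$.

Apply Fourier inversion to the off-diagonal entries of this matrix.
Lemma~\ref{lemma:bilinear} bounds each non-trivial coefficient, with any
conditions on the diagonal entries absorbed into $f_{1}$ and $f_{2}$. Hence, up
to an error $O(\kappa^{r^{2}}\theta^{1/2})$ in total variation, the
off-diagonal entries are uniform and independent of each other and of the
diagonal. This error is negligible, so we may work in that model.

Consider a principal submatrix of size $l$, and $u$ linearly independent
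vectors in $k^{l}$. If they lie in the kernel, then the off-diagonal entries of
each row satisfy at least $u-1$ independent affine conditions. The expected
number of independent $u$-tuples in the kernel is thus at most
$\kappa^{ul-(u-1)l} \leq \kappa^{r}$. So some principal submatrix has corank at
least $u$ with probability at most $2^{r}\kappa^{r}/\#\GL_{u}k$. For
$u = \lceil\LL^{2/3}\rceil$ this is negligible.
\end{proof}

\section{Global results} \label{s5}

\subsection{Moments}

\begin{proposition} \label{prop:moments}
Let $A$ be a finite marked ring, and let $n_{0}$ be sufficiently large in terms
of $\#A$. Then, uniformly over boxes $\BB$,
\[\EE_{M \in \BB}\,\#\Sur(R_{M},A) = z(A)^{-1} + o(1).\]
\end{proposition}

We first set up the induction. Choose surjections
\[A = A_{l} \to A_{l-1} \to \cdots \to A_{0} = k\]
with kernels isomorphic to $k$, and give each $A_{j}$ the induced marking. A
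\emph{$j$-point} of level $M$ is an element of $\Sur(R_{M},A_{j})$. It is a
full deformation to $A_{j}$ that factors through $G_{SM}$, is special at $M$,
and induces the marking.

By (\ref{eq:basis}), at most $(\log X)^{O(1)}$ deformations to $A_{j}$ factor
through $G_{SM}$. Every sum below over deformations, classes or characters also
has $(\log X)^{O(1)}$ terms. Negligible errors therefore remain negligible
after summation.

A \emph{slot} is either a prime dividing $M_{0}$ or one of the indices
$1,\ldots,r$. The \emph{pattern} of a $j$-point $\rho$ is a function $\pi$ from
the slots to $\{1,\ldots,j,\infty\}$. Its value at a slot is the least $i$ such
that the image of $\rho$ over $A_{i}$ ramifies at the corresponding prime, or
$\infty$ if $\rho$ is unramified there. Let $n_{j}(\pi)$ be the mean over $\BB$
of the number of $j$-points with pattern $\pi$.

Give the value $i \leq j$ the weight $(\kappa-1)\kappa^{-i}$, and give the
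value $\infty$ the weight $\kappa^{-j}$. Let $w_{j}(\pi)$ be the product of the
weights over all slots. Then $\sum_{\pi}w_{j}(\pi)=1$ and
$w_{j}(\pi) \geq (\log X)^{-O(1)}$. Let $\pi'$ be obtained from $\pi$ by
replacing the value $j$ by $\infty$, and put
\[\varrho = w_{j}(\pi)/w_{j-1}(\pi').\]
A slot contributes to $\varrho$ the factor $1$, $(\kappa-1)/\kappa$ or
$1/\kappa$, according as its value is less than $j$, equal to $j$, or $\infty$.

If $\rho$ is a deformation to some $A_{j}$, let $K(\rho)$ be the extension of
$K$ cut out by the projectivization of $\rho$ and by $\mu_{p^{l+1}}$. It is a
bounded extension. Whether $\rho$ is special at an unramified admissible prime
depends only on the Frobenius class in $\Gal(K(\rho)/F)$.

\begin{lemma} \label{lemma:stepA}
If $\pi$ takes the value $j$ at two or more of the indices $1,\ldots,r$, then,
up to a negligible error,
\[n_{j}(\pi) = \varrho\,\frac{z(A_{j-1})}{z(A_{j})}\,n_{j-1}(\pi').\]
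\end{lemma}
\begin{proof}
Let $V$ be the set of indices $i \leq r$ with $\pi(i) \in \{j,\infty\}$. Fix
the primes $\q_{i}$ for $i \notin V$, and let $D$ be their product with
$M_{0}$. A $(j-1)$-point of level $M$ with pattern $\pi'$ is a $(j-1)$-point
$\rho'$ of level $D$, with the pattern prescribed by $\pi'$, that is special at
$\q_{i}$ for all $i \in V$. Fix such a point $\rho'$ of level $D$, and let
$\Omega$ be the event that it is special at all these $\q_{i}$. It suffices to
show that, on averaging over $(\q_{i})_{i \in V}$, the mean number of
$j$-points with pattern $\pi$ above $\rho'$ is
\begin{equation} \label{eq:goal}
\varrho\,\frac{z(A_{j-1})}{z(A_{j})}\,\PP(\Omega),
\end{equation}
up to a negligible error.

Choose $\rhot$ as in Lemma~\ref{lemma:lift}. It does not depend on the varying
primes. Consider the deformations $(1+c)\rhot$, with $c$ as in
(\ref{eq:basis}). Such a deformation has pattern $\pi$ if and only if
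$t_{\q} \neq 0$ at the slots of value $j$ and $t_{\q}=0$ at the slots of value
$\infty$. There are $\kappa^{\omega(M)}\varrho$ such vectors $t$. These
deformations are all full. Indeed, a lifting of $\rho'$ that is not full is
obtained from $\rho'$ through a ring section $A_{j-1} \to A_{j}$, and so has no
new ramification.

On $\Omega$, by (\ref{eq:y}) and Lemma~\ref{lemma:lift}, the remaining
conditions are
\[y_{\q}(\rhot) + y_{\q}(c) = 0 \quad (\q \mid M), \qquad
(c|_{G_{v}})_{v \in S} \in u_{0} + U,\]
for a fixed $u_{0}$. We detect them with additive characters. These are indexed
by pairs $(b,\xi)$, where $b \in k^{\omega(M)}$ and where
$\xi \in \bigoplus_{v \in S}H^{1}(G_{v},\g^{*})$ gives a character trivial on
$U$. By the formula for the index of $U$, the pair $(0,0)$ contributes exactly
(\ref{eq:goal}). It remains to show that for $(b,\xi) \neq (0,0)$ the quantity
\begin{equation} \label{eq:phase}
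\EE\; 1_{\Omega} \sum_{h,t} \psi\Bigl(\sum_{\q \mid M} b_{\q}
\bigl(y_{\q}(\rhot)+y_{\q}(c)\bigr) +
\sum_{v \in S}\langle c,\xi_{v}\rangle_{v}\Bigr)
\end{equation}
is negligible.

Suppose first that $b_{m} \neq 0$ for some $m \in V$. Choose an index
$i \neq m$ with $\pi(i)=j$. Fix $h$, $t$, and all primes other than $\q_{m}$
and $\q_{i}$. The summand is then
\[\psi\bigl(b_{m}t_{i}\lk(\q_{m},\q_{i}) + b_{i}t_{m}\lk(\q_{i},\q_{m})\bigr)\]
times a function of $\q_{m}$ and a function of $\q_{i}$, both of absolute value
at most $1$. These functions include the self-linking terms and the factors of
$1_{\Omega}$. Since $b_{m}t_{i} \neq 0$, Lemma~\ref{lemma:bilinear} applies.

Suppose now that $b$ is supported on $D$. Put
\[\lambda(c) = \sum_{\q \mid D} b_{\q}y_{\q}(c) +
\sum_{v \in S}\langle c,\xi_{v}\rangle_{v}.\]
The sum over $h$ vanishes unless $\lambda$ is zero on $H^{1}(G_{S},\g)$, so
assume that it is. Put $c_{1}^{*} = \sum_{\q \mid D} b_{\q}c_{\q}^{*}$. By
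reciprocity, $\xi - (c_{1}^{*}|_{G_{v}})_{v \in S}$ annihilates
$H^{1}(G_{S},\g)$. By Poitou--Tate duality it is therefore the restriction of a
class $c_{2}^{*} \in H^{1}(G_{S},\g^{*})$. The class
$c^{*} = c_{1}^{*} + c_{2}^{*}$ restricts to $\xi$ at $S$ and ramifies wherever
$b_{\q} \neq 0$, so it is non-zero. For $i \in V$, reciprocity gives
\[\lambda(c_{\q_{i}}) = \sum_{v \in S \text{ or } v \mid D}
\langle c_{\q_{i}},c^{*}\rangle_{v} = -y_{\q_{i}}^{*}(c^{*}).\]
Choose an index $i$ with $\pi(i)=j$, and sum over $t_{i} \in k^{\times}$. We
see that (\ref{eq:phase}) contains the factor
\begin{equation} \label{eq:factor}
\EE\; 1_{\rho' \text{ special at } \q_{i}} \cdot
\bigl(\kappa \cdot 1_{y_{\q_{i}}^{*}(c^{*})=0} - 1\bigr).
\end{equation}

The composition factors of $\Gal(K(\rho')/K)$ under $G_{F}$ are $\g$ or
trivial. By Lemma~\ref{lemma:modules}, $c^{*}$ therefore maps $G_{K(\rho')}$
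onto $\g^{*}$. For an admissible element $\gamma$, the subspace
$(\gamma-1)\g^{*}$ has codimension one. So in each admissible coset of
$G_{K(\rho')}$, the condition $c^{*}(\gamma) \in (\gamma-1)\g^{*}$ holds for a
proportion $1/\kappa$ of the elements. At a Frobenius element this is the
condition $y_{\q_{i}}^{*}(c^{*})=0$. By Lemma~\ref{lemma:cheb}, applied to the
extension of $K(\rho')$ cut out by $c^{*}$, the factor (\ref{eq:factor}) is
negligible.
\end{proof}

\begin{lemma} \label{lemma:stepB}
If $\pi$ takes the value $j$ at no more than one of the indices $1,\ldots,r$,
then, up to a negligible error,
\[n_{j}(\pi) \leq \exp\bigl(O(\LL^{2/3})\bigr)\,\varrho\;n_{j-1}(\pi').\]
\end{lemma}
\begin{proof}
Let $V$ be the set of indices $i \leq r$ with $\pi(i)=\infty$. Fix the other
primes, and let $D$ be their product with $M_{0}$. By Lemma~\ref{lemma:selmer}
we may assume that $\#\Sel(D) \leq \exp(O(\LL^{2/3}))$. Fix a $(j-1)$-point
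$\rho'$ of level $D$ with the pattern prescribed by $\pi'$. By (\ref{eq:y}) and
Lemma~\ref{lemma:lift}(2), at most $\#\Sel(D)$ of the $j$-points $\rho$ of
level $D$ lie above $\rho'$.

Such a $\rho$ is full. By Lemma~\ref{lemma:full}, the elements of
$[G_{F},G_{F}]$ in the kernel of $\rho'$ map onto the kernel $\g$ of
$\SL_{n}A_{j} \to \SL_{n}A_{j-1}$, and they act trivially on $K(\rho')$. By
(\ref{eq:y}), $\rho$ is therefore special at a proportion $1/\kappa$ of the
admissible elements at which $\rho'$ is special. Lemma~\ref{lemma:cheb} gives
\[\PP(\rho \text{ special at } \q_{i}) =
\kappa^{-1}\,\PP(\rho' \text{ special at } \q_{i})\]
for $i \in V$, up to a negligible error. Multiply these identities over
$i \in V$, and sum over $\rho$ and $\rho'$. Since
$\varrho \geq \kappa^{-\#V-1-\omega(M_{0})}$ and
$\omega(M_{0}) \leq \LL^{1/2}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:moments}]
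For $j=0$ there is one pattern, and $n_{0}(\pi) = w_{0}(\pi) = z(k) = 1$. The
two lemmas give, by induction on $j$,
\begin{equation} \label{eq:upper}
n_{l}(\pi) \leq \exp\bigl(O(\LL^{2/3})\bigr)\,w_{l}(\pi)
\end{equation}
for every pattern $\pi$. Call $\pi$ \emph{ample} if it takes each of the values
$1,\ldots,l$ at two or more of the indices $1,\ldots,r$. For ample $\pi$,
Lemma~\ref{lemma:stepA} applies at every step. It gives
$n_{l}(\pi) = w_{l}(\pi)/z(A)$, up to a negligible error.

The patterns that are not ample have total weight
$O\bigl(r(1-\kappa^{-l})^{r}\bigr)$. Since $r \geq \eta\LL/3$, this is at most
$e^{-c\LL}$ for some $c>0$. By (\ref{eq:upper}) these patterns contribute
$o(1)$, and the ample patterns contribute $z(A)^{-1}+o(1)$.
\end{proof}

\subsection{Distribution and transversality}

We can now prove the theorem of the introduction.

\begin{theorem} \label{thm:law}
For every $j \geq 1$ and every finite marked ring $A$, the set of levels $M$
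with $R_{M}/\m^{j} \cong A$ has density
$\mu(R/\m^{j} \cong A) = \lim_{m} \PP(\RR_{m}/\m^{j} \cong A)$.
\end{theorem}
\begin{proof}
Given $\epsilon > 0$, take $\mathcal{T}$ and $\epsilon'$ as in
Lemma~\ref{lemma:moments}, and take $n_{0}$ large enough for all the rings in
$\mathcal{T}$. By Proposition~\ref{prop:moments} and
Lemma~\ref{lemma:moments}, for large $X$ the proportion of levels with
$R_{M}/\m^{j} \cong A$ in any box is within $\epsilon$ of
$\mu(R/\m^{j} \cong A)$. Now apply Lemma~\ref{lemma:boxes}.
\end{proof}

Call a property of marked rings \emph{open} if, whenever it holds for $R$,
there is a $j$ such that it holds for all $R'$ with
$R'/\m^{j} \cong R/\m^{j}$. If a property holds almost surely for every
$\RR_{m}$, then it holds $\mu$-almost surely by Lemma~\ref{lemma:limit}. If it
is also open, then Theorem~\ref{thm:law} shows that it holds for $R_{M}$ on a
set of levels of density one.

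\begin{theorem} \label{thm:proper}
Let $\A$ be a local condition. For a set of levels of density one,
\[\dim R_{M}(\A) = \max(\dim \Lambda/\A - s,\,0).\]
\end{theorem}
\begin{proof}
Let $e$ denote the right side. Lemma~\ref{lemma:pres} gives
$\dim R_{M}(\A) \geq e$ for every $M$. A Haar-random element of the maximal
ideal lies in a given non-maximal prime with probability zero. So almost surely
each $f_{i}$ lowers the dimension until it reaches zero, and
$\dim \RR_{m}(\A) = e$.

Finally, the condition $\dim R(\A) \leq e$ is open. It says that
$\m^{j} \subseteq (a_{1},\ldots,a_{e}) + \m^{j+1}$ in $R(\A)$, for some $j$ and
some $a_{i} \in \m$.
\end{proof}

Suppose now that $\Lambda/\A$ is a power series ring over $W$ in $s+d$
variables, with $d \geq 0$. By Lemma~\ref{lemma:pres}, $R_{M}(\A)$ is a
quotient of a power series ring over $W$ in $N+d$ variables by $N$ equations,
for some $N$. Its tangent space $\m/(p,\m^{2})$ thus has dimension $d+u(M)$ with
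$u(M) \geq 0$. We call $M$ \emph{unobstructed} if $u(M)=0$. In that case
$R_{M}(\A) \cong W[[T_{1},\ldots,T_{d}]]$.

\begin{theorem} \label{thm:smooth}
In this situation the following hold.
\begin{enumerate}
\item The set of levels with $u(M)=u$ has density
\[\kappa^{-u(u+d)}\prod_{i > u}(1-\kappa^{-i})
\prod_{i=1}^{u+d}(1-\kappa^{-i})^{-1}.\]
\item For a set of levels of density one, $R_{M}(\A)$ is a flat complete
intersection over $W$ of relative dimension $d$, and it is regular away from
its closed point. It is then a normal domain if $d \geq 1$, and factorial if
$d \geq 3$.
\end{enumerate}
\end{theorem}
\begin{proof}
The ring $\RR_{m}(\A)$ is the quotient of a power series ring over $W$ in $N+d$
variables by $N=m+s$ Haar-random equations. Its invariant $u$ is the corank of
a uniform $N \times (N+d)$ matrix over $k$, and the formula in (1) is the
limiting law of this corank. So (1) follows from Theorem~\ref{thm:law}.

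For (2), let $\Omega$ be the module of continuous differentials of $R(\A)$ over
$W$. Consider the property that $\Fitt_{d}\Omega$ contains a power of $\m$. It
holds almost surely for $\RR_{m}$, by Lemma~\ref{lemma:bertini}. It is open,
because the inclusion $\m^{j} \subseteq \Fitt_{d}\Omega + \m^{j+1}$ depends
only on $R(\A)/\m^{j+2}$. It therefore holds for a set of levels of density
one.

For such a level write $R_{M}(\A) = P/(f_{1},\ldots,f_{N})$, with $P$ a power
series ring over $W$ in $N+d$ variables. At each non-maximal prime $\p$
containing the $f_{i}$, the Jacobian matrix has rank $N$. Hence the $f_{i}$,
together with $p$ if $p \in \p$, are part of a regular system of parameters of
$P_{\p}$. Every minimal prime of $R_{M}(\A)$ is non-maximal. So the $f_{i}$
form a regular sequence, $p$ is not a zero divisor, and the punctured spectrum
is regular. Normality for $d \geq 1$ follows from Serre's criterion.
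Factoriality for $d \geq 3$ follows from Grothendieck's theorem that a complete
intersection which is factorial in codimension at most $3$ is factorial
\cite[XI, Corollaire 3.14]{SGA2}.
\end{proof}

\section{Examples} \label{s6}

We keep the hypotheses of the introduction, with the original set $S$.

\subsection{Unrestricted deformations}

Take $\A=0$ and put
\[d = (n^{2}-1)[F:\Q] - \sum_{v \mid \infty}\dim H^{0}(G_{v},\g).\]
The local lifting rings are flat over $W$. Their relative dimension is
$(n^{2}-1)(1+[F_{v}:\Q_{p}])$ for $v \mid p$ by \cite{BIP}, and $n^{2}-1$ at
the other finite places by \cite{Shotton}. Thus $\dim\Lambda = 1+s+d$, and
Theorem~\ref{thm:proper} shows that $R_{M}$ has the dimension $1+d$ predicted
by Mazur's conjecture at almost all levels.

If $H^{2}(G_{v},\g)=0$ for all $v \in S$, then Theorem~\ref{thm:smooth} applies
as well. For $n=2$ and $\kappa=7$ it gives the following.
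\[\begin{array}{lccl}
 & d & \text{unobstructed levels} & \text{almost all } R_{M} \\[2pt]
F=\Q,\ \rhob \text{ even} & 0 & 0.8368 & \text{finite, flat and reduced} \\
F=\Q,\ \rhob \text{ odd} & 2 & 0.9966 & \text{normal domains} \\
F \text{ imaginary quadratic} & 3 & 0.9995 & \text{factorial}
\end{array}\]
If $F=\Q$ and complex conjugation has eigenvalues $1$ and $-1$ with
multiplicities $a$ and $b$, then $d=2ab$. So for $n \geq 3$ and $ab \neq 0$,
almost all of the rings are factorial.

\subsection{Weight $\boldsymbol{12}$, $\boldsymbol{p=17}$}

Let $\rhob$ be the mod $17$ representation of the discriminant form $\Delta$,
with $S=\{17,\infty\}$. Its image contains $\SL_{2}\F_{17}$ by \cite{SD}, and
$H^{2}(G_{S},\g)=0$ by \cite{Weston2}. Poitou--Tate duality then gives
$H^{2}(G_{17},\g)=0$. Although $R_{1} \cong W[[T_{1},T_{2}]]$, the obstructed
levels have positive density
\[1-\prod_{i \geq 3}(1-17^{-i}) = 0.000216\ldots.\]
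At almost all of them, $R_{M}$ is still a three-dimensional normal domain whose
only possible singularity is its closed point.

\subsection{Crystalline conditions}

Let $\A$ be the condition of being crystalline at the places above $p$, with
fixed regular Hodge--Tate weights, and assume that such local liftings exist.
By \cite{Kisin2} one has $\dim\Lambda/\A = 1+s-l_{0}$, where
\[l_{0} = \sum_{v \mid \infty}\dim H^{0}(G_{v},\g) - [F:\Q]\,\frac{n(n-1)}{2}.\]
If $l_{0}>0$, as happens when $F$ has a complex place, then $R_{M}(\A)$ is
finite for almost all $M$. At such a level there is no crystalline lift of the
given weights to characteristic zero.

Suppose that $l_{0}=0$, and let $\mathfrak{b} \supseteq \A$ be any local
condition whose zero locus is nowhere dense in $\Spec \Lambda/\A$. Then
$\dim\Lambda/\mathfrak{b} \leq s$. So at almost all levels, none of the
characteristic zero lifts satisfies $\mathfrak{b}$.

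\end{document}
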